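# The exact threshold for random regular NAE-SAT and hypergraph 2-colouring for every k ≥ 8

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ding, Sly and Sun located the satisfiability threshold $d_\star(k)$ of random regular $k$-NAE-SAT for $k$ above an unspecified constant. We prove their formula for every $k\ge8$. In the same range we prove that $d_\star(k)$ is the 2-colourability threshold of random regular $k$-uniform hypergraphs, which was open even for large $k$. We also show that $d_\star(k)$ is not an integer, so a zero–one law holds at every degree.

## 1. Introduction

Take $n$ variables with $d$ half-edges each and $nd/k$ clauses with $k$ slots each, and match half-edges to slots uniformly at random. Each clause carries signs $L\in\{\pm1\}^k$. An assignment $\tau\in\{\pm1\}^n$ satisfies the clause if its $k$ literals (sign times variable value) are not all equal. Independent uniform signs give *random regular NAE-SAT*. Taking all signs to be $+1$ gives *2-colouring of a random regular hypergraph*. We fix $d,k$ and let $n\to\infty$; "whp" means with probability tending to one.

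Put $\lambda=k\log2$, $d_-=(2^{k-1}-2)\lambda$ and $d_+=2^{k-1}\lambda$. For real $d\in[d_-,d_+]$, let $x\in[\frac12-2^{-k},\frac12]$ solve
$$\frac{1-2x}{1-x}=\Big(\frac{1-2x^{k-1}}{1-x^{k-1}}\Big)^{d-1},\tag{1}$$
and define
$$\Phi(d)=(d-1)\log(1-x^{k-1})-\log(1-x)-\Big(d-\frac dk-1\Big)\log(1-2x^k).\tag{2}$$
Let $d_\star(k)$ be the largest zero of $\Phi$.

### Previous results

Ding, Sly and Sun [DSS] proved that $d_\star$ is the NAE-SAT threshold for $k\ge k_0$, with $k_0$ unspecified. They left open whether $d_\star$ can be an integer, in which case the zero–one law would fail at $d=d_\star$. Later work on the number and structure of solutions [SSZ, NSS] also assumes that $k$ is sufficiently large.

Dall'Asta, Ramezanpour and Zecchina [DRZ] predicted the same threshold for 2-colouring. Chang, Kolhe and Sohn proved the upper bound in both models for all $k\ge3$. We use the following part of their work.

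**Theorem A** ([CKS, Theorem 1.1]). *For $k\ge5$ and $d\in[d_-,d_+]$, equation (1) has a unique solution in the stated interval, and $\Phi$ has a zero in $[d_-,d_+]$. For integers $d>d_\star(k)$, both models are whp unsatisfiable.*

To my knowledge, no matching lower bound was known for any explicit $k$ in NAE-SAT, or for any $k$ in 2-colouring. Recent advances for all $k\ge3$ concern independently sampled clauses. They include the existence of limiting thresholds [Ca, Z] and the survey propagation upper bound for $k$-SAT [AV].

### New result

**Theorem 1.** *Let $k\ge8$.*

1. *The number $d_\star(k)$ is not an integer.*
2. *Let the sign vectors of the clauses be i.i.d. with any fixed law $\omega$ on $\{\pm1\}^k$. For every integer $d<d_\star(k)$, the formula is whp satisfiable.*

*Consequently, for both NAE-SAT and hypergraph 2-colouring, the probability of satisfiability tends to $1$ if $d\le\lfloor d_\star(k)\rfloor$ and to $0$ otherwise.*

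By the table in [CKS], the largest satisfiable degrees for $k=8,9,10$ are $704$, $1591$ and $3542$. The theorem passes to uniform simple hypergraphs, since simplicity has probability bounded away from zero. The cases $3\le k\le7$ are not settled here.

As in [DSS], we apply the second moment method to frozen configurations, or *covers*. Following an idea from [CZ, CP], we count only covers that are isolated from nearby ones. The main new step is a direct entropy inequality (Proposition 9), valid for all signs, which replaces the classification of stationary points in [DSS]. Small subgraph conditioning then gives probability tending to one. Part 1 is number-theoretic.

Throughout, $k\ge8$. Unless stated otherwise, a numerical bound is obtained at $k=8$, the bounding expression being decreasing in $k$. We write $H$ for entropy and $D$ for relative entropy. We often use the Gibbs inequality
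$$D(P\|Q)\ge E_P\Theta-\log Q(e^\Theta),$$
which holds for a probability measure $P$ and any finite measure $Q$.

## 2. The fixed point

For $d\in[d_-,d_+]$ set
$$\eta=1-2x,\quad u=x^{k-1},\quad \rho=\frac u{1-u},\quad v=1-\rho,\quad w=v^{d-1},\quad W=v^d,$$
$$\Lambda=(d-1)\rho,\quad p=\frac{\rho}{1-W},\quad p'=\frac p{1-p},\quad Z_c=1-2x^k,\quad Z_v=2(1-u)^d-(1-2u)^d.$$
Equation (1) says $\eta=w(1+\eta)/2$. It gives $Z_v=(1-u)^{d-1}Z_c/(1-x)$, and hence
$$\Phi=\log Z_v-(d-d/k)\log Z_c.\tag{3}$$

**Lemma 2.** *We have*
$$\Lambda\ge\lambda-0.19,\qquad W\le w\le1.21\cdot2^{-k},\qquad \eta\le0.61\cdot2^{-k},\qquad p'\le1.021\cdot2^{1-k}.$$
*Moreover $\Phi$ is strictly decreasing, so $\Phi(d)>0$ for $d_-\le d<d_\star$.*

*Proof.* Since $\rho\ge2^{1-k}(1-(k-1)\eta)$,
$$\Lambda\ge\lambda-(4\lambda+2)2^{-k}-\lambda(k-1)\eta\ge\lambda-0.0945-0.1517\cdot2^k\eta.$$
Also $w\le e^{-\Lambda}$. Starting from $2^k\eta\le2$, these inequalities and $\eta=w(1+\eta)/2$ give successively $2^k\eta\le0.76,\ 0.62,\ 0.61$. The four bounds follow.

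The solution $\eta$ is a fixed point of $\eta\mapsto w/(2-w)$. The derivative of this map there is at most $\lambda(k-1)w<1$, so $x$ is smooth in $d$. By (1), the right side of (3) is stationary in $x$. Using $1-u\le Z_c$, we get
$$\Phi'(d)=\log(1-u)-\Big(1-\frac1k\Big)\log Z_c+\frac{W\log(1/v)}{2-W}\le-\frac{2xu}k+Wu<0.\qquad∎$$

### Proof of Theorem 1(1)

The Mahler measure of an algebraic integer $\alpha$ is $\mathrm M(\alpha)=\prod\max(1,|\alpha_i|)$, the product being over its conjugates. Smyth's theorem [Sm] states that $\mathrm M(\alpha)\ge1.3247$ if $\alpha\ne0$ is not conjugate to $1/\alpha$.

Suppose that $d=d_\star$ is an integer. Put $y=1/x$, $Y=y^{k-1}$ and $m=kd-d-k$. Equations (1) and $\Phi=0$ become
$$(y-1)(Y-2)^{d-1}-(y-2)(Y-1)^{d-1}=0,\tag{4}$$
$$(Y-1)^{k(d-1)}-(y-1)^k(y^k-2)^m=0.\tag{5}$$
The polynomial in (4) is monic in $y$, so $y$ is an algebraic integer. Let $g$ be its degree and $\mathcal N$ the absolute value of its norm.

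*The norm is small.* The minimal polynomial of $y$ divides (4) and (5). Comparing constant terms, $\mathcal N$ divides $2^{d-1}-2$ and one of $2^m\pm1$. Thus $\mathcal N$ is odd and $2^{d-2}\equiv1\pmod{\mathcal N}$. Since $m=(k-1)(d-2)+k-2$, it follows that $\mathcal N$ divides one of $2^{k-2}\pm1$. In particular $\mathcal N\le2^{k-1}$.

*The degree is small.* We have $v=(Y-2)/(Y-1)$. Suppose that some conjugate has $|Y|<1.4$. For that conjugate,
$$|Y-2|^2-1.96|Y-1|^2=2.04-0.96|Y|^2-0.08\operatorname{Re}Y>0,$$
so $|v|>1.4$. But (4) gives
$$|v|^{d-2}=\frac{|y-2|\,|1+y+\dots+y^{k-2}|}{|Y-2|}\le8k,$$
which is impossible for $d\ge d_-$. Hence every conjugate has $|y|\ge1.4^{1/(k-1)}$. Together with $\mathcal N\le2^{k-1}$, this gives $g\le2.07(k-1)^2$.

*The Mahler measure of $v$ is too small.* Dividing (4) by $y-1$ shows that $Y-1$ divides $(Y-2)^{d-1}$ in $\mathbb Z[y]$. So $Y-1$ is a unit, and so is its divisor $y-1$. Thus $v$ is an algebraic integer. It generates $\mathbb Q(y)$, because $y=(2-w)/(1-w)$. From $v^{d-1}=(y-2)/(y-1)$ we obtain
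$$\mathrm M(v)^{d-1}=\prod_i\max(|y_i-1|,|y_i-2|)\le3^g\mathcal N\le e^{2.4(k-1)^2}.$$
Hence $\mathrm M(v)\le e^{0.17}<1.3247$, and $v$ is conjugate to $1/v$. The corresponding conjugate of $y$ is $(1-2w)/(1-w)\in(0,1)$. This contradicts the lower bound on the conjugates of $y$. ∎

## 3. A second moment criterion

Let $\Sigma$ be a finite alphabet with an involution $\sigma\mapsto-\sigma$. Let $\mu_v$ and $\mu_c$ be laws on $\Sigma^d$ and $\Sigma^k$. Assume that both are exchangeable and invariant under global negation, with the same one-letter marginal $\pi>0$. Let $\mu_L$ be the law of $(L_i\sigma_i)_i$ for $\sigma\sim\mu_c$.

A *labelling* of a formula puts a letter on each edge. Each variable must see a word in $\operatorname{supp}\mu_v$, and each clause with signs $L$ must see a word in $\operatorname{supp}\mu_L$.

Let $\mathcal H$ be the mean-zero subspace of $L^2(\pi)$. Let $M_v,M_c$ be the operators $h\mapsto E[h(\sigma_2)\mid\sigma_1]$ on $\mathcal H$ under $\mu_v,\mu_c$. Let $\vartheta$ be the spectral radius of $T=M_vM_c$. We assume:

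- **(H1)** For all $\sigma,\tilde\sigma\in\Sigma$, some integer signed measure on $\operatorname{supp}\mu_c$ has first marginal $\delta_\sigma-\delta_{\tilde\sigma}$ and all other marginals zero.
- **(H2)** $(d-1)(k-1)\vartheta^2<1$, $\;|\Sigma|\vartheta<1$, and $H(\mu_v)+\frac dkH(\mu_c)-dH(\pi)>0$.

Condition on the signs. We may assume that their empirical law $\omega_n$ has the same support as $\omega$ and tends to $\omega$. Fix a *type*, meaning the number of occurrences of each word at the variables and at the clauses of each sign class. We choose these numbers within $O(1)$ of the values prescribed by $\mu_v$ and $\mu_L$, with equal letter counts on the two sides. This is possible by rounding and then correcting with (H1). From now on, labellings have this type.

In the *planted model*, words of this type are placed first. Half-edges are then matched uniformly to slots carrying the same letter.

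A *coupling* consists of a coupling $P_v$ of $\mu_v$ with itself and couplings $P_L$ of each $\mu_L$ with itself. We require that both sides give the same law $\gamma$ for the pair of letters at a uniform coordinate, where $L\sim\omega_n$ on the clause side. Let $I_v$ and $I_e$ be the mutual informations of $P_v$ and $\gamma$. Let $I_c$ be the $\omega_n$-average of the mutual informations of the $P_L$. Put
$$\Delta=I_v+\tfrac dkI_c-dI_e.$$

**Proposition 3.** *Let $d\ge2$ and assume (H1) and (H2). Suppose that there are a notion of good labelling and a set $\mathcal U\ni\pi\otimes\pi$ of laws on $\Sigma^2$ with the following properties.*

- **(H3)** *The planted labelling is whp good.*
- **(H4)** *Given a good labelling, all but $e^{o(n)}$ labellings of the same formula have joint empirical edge law with it in $\mathcal U$.*
- **(H5)** *For a constant $c_0>0$, every coupling with $\gamma$ in a fixed neighbourhood of $\mathcal U$ satisfies $\Delta\ge c_0(I_v+I_c)$.*

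*Then whp the formula has a good labelling.*

*Proof.* We use the small subgraph conditioning theorem of Robinson and Wormald, in the form of [J] and [W, Theorem 4.1]. It states that $P(Y>0)\to1$ for a non-negative variable $Y$ under these conditions:

- counts $C_i$ converge jointly to independent Poisson variables with means $\lambda_i>0$;
- under the $Y$-biased law, their joint factorial moments converge to those of independent Poisson variables with means $\lambda_i(1+\delta_i)$, where $\delta_i>-1$;
- $\limsup EY^2/(EY)^2\le\exp\sum_i\lambda_i\delta_i^2<\infty$.

Let $X$ count labellings and $Y$ count good labellings.

*First moment.* We have $EX=N_vN_c/N_e$. Here $N_v$, $N_c$ and $N_e$ count the arrangements of variable words, of clause words within their sign classes, and of the $nd$ letters. By Stirling's formula and (H2), $EX$ grows exponentially. The $X$-biased law is the planted law, so $EY\sim EX$.

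*Second moment.* The exceptional pairs in (H4) contribute $e^{o(n)}EX=o((EX)^2)$. Any other pair has contingency tables $\Gamma_v$, $(\Gamma_L)$ and $\Gamma$, for variable words, clause words and letters respectively. The expected number of pairs with given compatible tables is
$$(EX)^2\;\frac{P(\Gamma_v)\prod_LP(\Gamma_L)}{P(\Gamma)},\tag{6}$$
where each probability refers to two independent uniform arrangements.

The normalised tables satisfy the linear constraints defining a coupling up to $O(1/n)$. Mix them with the product coupling with weight $C/n$ and make a linear correction. This gives an exact coupling at distance $O(1/n)$, for which the fraction in (6) equals $n^{O(1)}e^{-n\Delta}$. By (H5) and Pinsker's inequality, tables farther than $n^{3/5}$ from their means contribute $o(1)$ to $EY^2/(EX)^2$.

Within that window, Stirling's formula shows that each probability in (6) is $1+o(1)$ times its Gaussian approximation. In this approximation, for a table of $N$ words with law $\mu$, a statistic $F$ that is centred in each argument has variance $N\,E_{\mu\otimes\mu}F^2$. Apply this to $F=\sum_ih(\sigma_i)h'(\sigma'_i)$. On $\mathcal H\otimes\mathcal H$, the limiting covariance of $\Gamma/\sqrt{nd}$ is the identity for the letter arrangement. For the variable and clause arrangements it is, respectively,
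$$A=\mathrm{Id}+(d-1)M_v\otimes M_v,\qquad B=\mathrm{Id}+(k-1)E\big[(M_cU_s)\otimes(M_cU_s)\big].$$
Here $U_+$ is the identity and $(U_-h)(\sigma)=h(-\sigma)$. The random sign is $s=L_iL_j$, with $L\sim\omega$ and $i\ne j$ uniform.

Tensor products of the measures in (H1) show that integer clause tables with zero margins map *onto* the lattice of integer letter tables with zero margins. Hence $B$ is invertible. Moreover, summing the Gaussian weights of the clause tables over a given $\Gamma$ yields $1+o(1)$ times the Gaussian weight with covariance $B$, on the same lattice as for $P(\Gamma)$.

The remaining sum over $\Gamma_v$ is a Riemann sum for $E[\phi_B(G)/\phi_{\mathrm{Id}}(G)]$, where $G\sim N(0,A)$ and $\phi$ denotes Gaussian density. It converges because the total quadratic form is the Hessian of $\Delta$ at the product coupling, which is positive definite by (H5). Evaluating the integral gives
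$$\limsup\frac{EY^2}{(EY)^2}\le\det(A+B-AB)^{-1/2}=\det(\mathrm{Id}-\mathcal K)^{-1/2},\tag{7}$$
where $\mathcal K=(d-1)(k-1)(T\otimes T)E[U_s\otimes U_s]$. Since $U_-$ commutes with $M_v$ and $M_c$, (H2) shows that $\mathcal K$ has spectral radius below one.

*Cycles.* Let $C_{j,s}$ count cycles through $j$ clauses whose $2j$ edge signs have product $s$. The standard factorial moment count in the configuration model gives independent Poisson limits with means
$$\lambda_{j,s}=\frac{((d-1)(k-1))^j}{2j}P(s_1\cdots s_j=s),$$
where the $s_i$ are independent copies of the random sign above. Discard the classes with mean zero.

In the planted model, a prescribed edge with letter $\sigma$ has probability asymptotic to $1/(nd\pi(\sigma))$. Summing over the letters around each cycle multiplies its contribution by $1+\delta_{j,s}$, where $\delta_{j,s}=\operatorname{tr}(T^jU_s)$. By (H2), $\delta_{j,s}>-1$. By (H3) and Cauchy–Schwarz, restricting to good labellings does not change the limiting factorial moments. Finally,
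$$\sum_{j,s}\lambda_{j,s}\delta_{j,s}^2=\sum_{j\ge1}\frac{\operatorname{tr}\mathcal K^j}{2j}=-\tfrac12\log\det(\mathrm{Id}-\mathcal K),$$
which matches (7). ∎

## 4. Covers

In Sections 4 and 5, $d$ is an integer with $d_-\le d<d_\star$.

### 4.1 The model

A letter is a pair $(\tau,b)$. It is either *free*, $(0,0)$, or *frozen*, with $\tau=\pm1$ and $b\in\{0,1\}$. Negation acts on $\tau$. An edge with $b=1$ is *forcing*.

Under $\mu_v$, all $d$ letters have the same value $\tau$. The free word has probability $\varepsilon:=W/(2-W)$. A word with $\tau=\pm1$ and bit vector $b\ne0$ has probability $\rho^{|b|}v^{d-|b|}/(2-W)$. Thus $P(b_1=1\mid\tau=\pm1)=p$.

To sample $\mu_c$, draw $k$ independent values from the law $q$ with $q(\pm1)=x$ and $q(0)=\eta$. Condition on their being neither all $+1$ nor all $-1$. If one value is $0$ and all the others equal $s=\pm1$, replace the $0$ by $-s$. Finally, set $b_i=1$ exactly when value $i$ is nonzero and opposite to all the others. At most one slot is forcing.

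On their supports, $\mu_v=\prod_i\hat h(\sigma_i)/Z_v$ and $\mu_c=\prod_i\dot h(\sigma_i)/Z_c$, where:

| letter | $(\pm1,1)$ | $(\pm1,0)$ | $(0,0)$ |
|---|---|---|---|
| $\hat h$ | $u$ | $1-2u$ | $1-2u$ |
| $\dot h$ | $1-x$ | $x$ | $\eta$ |

By (1), both laws have marginal $\pi=\dot h\hat h/Z_c$. In particular,
$$\kappa:=\frac\eta\varepsilon=1+\frac{2u(1-x)}{1-2u}\in[1,\;1+1.02\cdot2^{1-k}].$$
By (3), $H(\mu_v)+\frac dkH(\mu_c)-dH(\pi)=\Phi(d)>0$.

Labellings in this model are called *covers*. A cover is determined by its values $\tau\in\{0,\pm1\}^n$. We also write $\pi$ for the law of the value of a letter.

### 4.2 Clause moments, and conditions (H1) and (H2)

The functions $1$, $\psi_1(\tau)=\tau$ and $\psi_2(\tau)=1-\mathbf 1\{\tau=0\}/\varepsilon$ are orthogonal under $\pi$. A *monomial of type $(a,j)$* is a product of $a$ factors $\psi_1$ and $j$ factors $\psi_2$ at distinct slots. Let $m_{a,j}$ be its mean under $\mu_c$. Its mean under $\mu_L$ is $\pm m_{a,j}$. Put
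$$c=\frac{2x^k}{Z_c}\le\frac1{2^{k-1}-1},\qquad N=\frac{1+\eta}{1-\eta}\le1.0048.$$

**Lemma 4.** *We have $m_{0,1}=0$, and $m_{a,j}=0$ for odd $a$. Also $|m_{a,1}|\le1.03c$, and*
$$|m_{a,j}|\le cN^a(7/4)^j\qquad\text{for }(a,j)\ne(0,0).$$

*Proof.* The vanishing statements follow from the marginals and from symmetry. For even $a$, the sampling rule gives
$$m_{a,j}=\mathbf 1\{a=0\}\frac{(1-\kappa)^j}{Z_c}-c-c\,\frac{\eta a-\kappa j}{x}.$$
The three terms come from the product law, the two excluded words, and the replacement step.

For $j=0$, use $1+\eta a/x\le N^a$. For $j\ge1$, use $\kappa/x\le2.021$, $\eta k/x\le0.04$ and $(\kappa-1)^2/Z_c\le0.009c$. These give $|m_{a,j}|\le(2.021j-0.991)c\le(7/4)^jc$. ∎

For (H1), consider a word containing two letters $(1,0)$ and two letters $(-1,0)$. Any further slot can be changed freely among the three non-forcing letters. So every difference of non-forcing letters can be realised in any single marginal. To obtain the forcing letters, subtract the all-free word from a forcing word and cancel the other $k-1$ marginals.

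For (H2), split $\mathcal H$ into $\operatorname{span}(\psi_1,\psi_2)$ and its orthogonal complement. On the first part $M_v$ is the identity. On the second it is multiplication by $-Wp'$, since $E[b_1b_2\mid\tau=\pm1]=\rho p$. The compression of $M_c$ to the first part is diagonal, with norm at most $cN^2/(1-\varepsilon)\le1.02\cdot2^{1-k}$. Bounding the other blocks by $\|M_c\|\le1$ gives
$$\vartheta^2\le\big\||M_v|^{1/2}M_c|M_v|^{1/2}\big\|^2\le(1.02\cdot2^{1-k})^2+2Wp'+(Wp')^2\le9.2\cdot4^{-k}.$$
Thus $(d-1)(k-1)\vartheta^2\le0.7$ and $5\vartheta<1$.

### 4.3 Good covers

**Lemma 5.** *Whp the planted cover extends to a satisfying assignment.*

*Proof.* We follow [DSS, §7]. Call a clause *residual* if it does not contain two opposite frozen literals. Such a clause has at least two free slots. Consider the graph formed by the free variables and the residual clauses. Its mean branching number is
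$$(d-1)(k-1)\,\mu_c(\tau_2=0,\text{ residual}\mid\tau_1=0)\le\frac{2d(k-1)\eta(1-x)^{k-2}}{1-2u}<0.4.$$
So the expected number of paths through $j=O(\log n)$ clauses is $O(n\,0.4^j)$, and whp all paths have length $O(\log n)$.

A component with two cycles contains a path with two extra edges among its vertices. The expected number of these with length $O(\log n)$ is $O(n^{-1}\sum_jj^20.4^j)$. Hence whp each component has at most one cycle.

In a tree component, assign a root variable and work outwards, satisfying each clause with one of its unassigned variables. In a unicyclic component, first assign the cycle variables so that each cycle clause with a frozen literal is satisfied by the variable preceding it. Every other cycle clause has a free variable off the cycle, so the outward procedure finishes the assignment. ∎

A set $A$ of frozen variables is a *stopping set* if every clause forcing a variable of $A$ has a further slot occupied by a variable of $A$. For $s=\pm$, let $A_s$ be the set of variables in $A$ with value $s$. Let $\delta_s$ be the density of $A_s$ among all variables with value $s$. Set
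$$\delta_0=\frac{0.31}7\quad(k=8),\qquad \delta_0=\frac{0.4}{k-1}\quad(k\ge9).$$
A cover is *rigid* if it has no stopping set with $|A|\ge\sqrt n$ and $\delta_+,\delta_-\le\delta_0$.

**Lemma 6.** *Whp the planted cover is rigid.*

*Proof.* Define
$$G(t)=E_{\mu_v}\big[(1-e^{-t})^{|b|}\,\big|\,\tau=1\big]=\frac{(1-\rho e^{-t})^d-W}{1-W}.$$
Then $G(0)=0$, and $G$ is convex on $[0,1]$ because $d\rho e^{-t}>1$ there. Integrating $d\rho(1-\rho y)^{d-1}\le d\rho e^{-\Lambda y}$ over $y\in[e^{-t},1]$ gives
$$G(t)\le1.0062\big(e^{-\Lambda e^{-t}}-e^{-\Lambda}\big).$$
The right side decreases in $\Lambda$, so we may substitute $\Lambda=\lambda-0.19$.

At $t=1.035(k-1)\delta_0$, this bounds $eG(t)/\delta_0$ by $0.978$ for $k=8$ and by $0.88$ for $k=9$. For $k\ge10$, dropping the term $-e^{-\Lambda}$ gives the bound $0.72$. By convexity,
$$e\,G\big(1.035(k-1)\delta\big)\le0.98\,\delta\qquad(0\le\delta\le\delta_0).\tag{8}$$

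Fix $A$ with $\delta_\pm\le\delta_0$, and mark the non-forcing slots matched to $A$. Among slots with letter $(s,0)$, the marked ones form a uniform subset of density at most $1.008\delta_s$. At the cost of a factor $O(n^2)$ in probability, we may replace these subsets by independent marks with the same densities.

We have $1-1.008\delta\ge e^{-1.035\delta}$ for $\delta\le0.05$. So a forcing clause has a marked slot with probability at most $1-\exp(-1.035\sum_i\delta_{\tau_i})$, where the sum is over its $k-1$ non-forcing slots.

Let $\bar\delta_s\le\delta_0$ be the average of $\delta_{\tau_i}$ over the non-forcing slots of the clauses forcing the value $s$. Negation symmetry of each $\mu_L$ gives
$$\bar\delta_++\bar\delta_-=\delta_++\delta_-+O(1/n).\tag{9}$$
By Jensen's inequality, the average marking probability of those clauses is at most $\theta_s=1-e^{-1.035(k-1)\bar\delta_s}$.

The $j_s$ forcing half-edges of $A_s$ are matched to a uniform subset of those clauses, independently of the marks. By Maclaurin's inequality, $A$ is a stopping set with probability $O(n^2)\,\theta_+^{j_+}\theta_-^{j_-}$.

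Now sum over sets with given $|A_+|$ and $|A_-|$. The $\ell$-th elementary symmetric polynomial of non-negative numbers $y_i$ is at most $(e\sum y_i/\ell)^\ell$. Together with (8), this bounds the sum, for large $n$, by
$$O(n^2)\prod_s\big(0.99\,\bar\delta_s/\delta_s\big)^{|A_s|}\le O(n^2)\,0.99^{|A|}.$$
The last step uses $\log y\le y-1$ and (9). Summing over sizes with $|A|\ge\sqrt n$ gives $o(1)$. ∎

Call a cover *good* if it is rigid and extends to a satisfying assignment. Lemmas 5 and 6 give (H3). For a joint law of two values $(\tau,\tau')$, put
$$r=\frac{|E\tau\tau'|}{1-\varepsilon},\qquad\text{and set}\qquad r_8=0.92,\qquad r_k=1-\frac{0.77}{k-1}\quad(k\ge9).$$

**Lemma 7.** *Condition (H4) holds with $\mathcal U=\{r\le r'\}$ for some $r'<r_k$.*

*Proof.* Let $\tau$ be a good cover and $\tau'$ any cover. Let $A$ be the set of variables that are frozen in $\tau$ and have a different value in $\tau'$. This is a stopping set, because a forcing clause whose other slots are unchanged still forces the same value.

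The two covers have equally many free variables, so they differ in at most $2|A|$ places. Hence only $e^{o(n)}$ covers $\tau'$ have $|A|<\sqrt n$.

For any other $\tau'$, let $\nu$ be the joint empirical law of the values. We ignore errors of order $1/n$ and write $\pi_+=(1-\varepsilon)/2$. By rigidity, after exchanging signs if necessary, $a:=\pi_+-\nu_{++}\ge\pi_+\delta_0$. Then $\nu_{+-},\nu_{-+}\ge a-\varepsilon$ and $\nu_{--}\le\pi_+-a+\varepsilon$. Therefore
$$\frac{E\tau\tau'}{1-\varepsilon}\le1-2\delta_0+\frac{3\varepsilon}{1-\varepsilon}<r_k.$$
The same argument applies to $-\tau'$. ∎

## 5. The entropy inequality

Let
$$J(r)=\frac{(1+r)\log(1+r)+(1-r)\log(1-r)}2\ge\frac{r^2}2,\qquad E_k(z)=\frac{(1+z)^k+(1-z)^k}2-1,$$
and put $\Psi(r)=0.7042\cdot2^{-7}E_8(1.0072r)$.

**Lemma 8.**

1. *For $0\le z\le1$, $\;2^{1-k}E_k(z)\le((1+z)/2)^k$. For $0\le z\le0.93$, the left side is non-increasing in $k\ge8$.*
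2. *For $0\le r\le0.3$, $\;\Psi(r)\le0.194r^2$.*
3. *For $0.3\le r\le0.92$, $\;0.9976J(r)-\Psi(r)\ge0.006$. Also $J(0.92)>0.525$.*

*Proof.* The first bound is immediate. The monotonicity follows from
$$2E_k-E_{k+1}=(1-z^2)(1+E_{k-1})-1\ge z^2(20-21z^2)\ge0.$$

Direct evaluation gives $\Psi(0.3)<0.0174$, $\Psi(0.75)<0.2426$ and $\Psi(0.92)<0.5168$. Since $\Psi(r)/r^2$ increases, part 2 follows. For the same reason, on $[0.3,0.75]$ the difference in part 3 is at least $(0.4988-0.4313)r^2>0.006$.

On $[0.75,0.92]$, bound the convex function $0.9976J$ below by its tangent at $0.92$. We have $J(0.92)=0.52520\ldots$ and $J'(0.92)=\frac12\log24$. The tangent therefore exceeds $0.254$ and $0.5239$ at the two endpoints. Convexity of $\Psi$ completes the proof. ∎

**Proposition 9.** *There is $c_0=c_0(d,k)>0$ such that every coupling of the cover model with $r\le r_k$ satisfies $\Delta\ge c_0(I_v+I_c)$.*

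### 5.1 Decomposition

Let $\nu$ be the law of $(\tau,\tau')$ under $\gamma$, and let $I$ be its mutual information. Replace $\tau'=0$ by a fair sign. Data processing and convexity then give
$$I\ge(1-\varepsilon)J(r)\ge0.9976J(r)\ge0.4988r^2.\tag{10}$$

Put $\varphi_i=(b_i-p)/(1-p)$ on frozen letters and $\varphi_i=0$ on free letters. Under $\mu_v$, given $\tau=\pm1$, the bit vector has density
$$g(b)=\frac{\prod_i(1-W\varphi_i)-W\prod_i(1-\varphi_i)}{1-W}\tag{11}$$
with respect to $\mathrm{Ber}(p)^{\otimes d}$. At a free variable set $g=1$. Primes on $b,\varphi,g$ refer to the second copy.

Let $P_{\tau\tau'}$ be the law of $(b,b')$ under $P_v$ given $(\tau,\tau')$, and let $\gamma_{\tau\tau'}$ be its average one-coordinate marginal. Define
$$\ell_{\tau\tau'}=E_{P_{\tau\tau'}}\log(gg')-D\big(P_{\tau\tau'}\|\gamma_{\tau\tau'}^{\otimes d}\big),\qquad \mathcal V=E_\nu\,\ell_{\tau\tau'}.$$

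A clause word is determined by its values. With $\chi=\nu/(\pi\otimes\pi)$, define
$$Q_L=(\mu_L\otimes\mu_L)\prod_{i=1}^k\chi(\tau_i,\tau_i'),\qquad \mathcal C=\sum_L\omega_n(L)D(P_L\|Q_L).$$
The measure $Q_L$ is not normalised.

The chain rule gives $I_v-I=d(I_e-I)-\mathcal V$ and $I_c=kI+\mathcal C$. Therefore
$$\Delta=I-\mathcal V+\tfrac dk\mathcal C.\tag{12}$$

### 5.2 The variable term

**Lemma 10.** *We have $\mathcal V\le-\log(1-W)<0.0048$. If $\tau\tau'=0$, then $\ell_{\tau\tau'}\le0$. Otherwise*
$$\ell_{\tau\tau'}\le1.6W\min(1,K_{\tau\tau'}^2),\qquad\text{where }K_{\tau\tau'}=d\,E_{\gamma_{\tau\tau'}}[\varphi\varphi'].$$

*Proof.* For a smooth function $F$ on $[0,1]$, the remainder formula for linear interpolation gives
$$\frac{F(W)-WF(1)}{1-W}=F(0)-\frac W2F''(\xi)\quad\text{for some }\xi\in[0,1].\tag{13}$$
Apply this to the convex function $F(a)=(1-aE\varphi)^d$. By (11), $g$ has mean at most one under *every* i.i.d. law of the bits.

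The Gibbs inequality now gives $\ell_{\tau\tau'}\le E\log g'$, and symmetrically $\ell_{\tau\tau'}\le E\log g$. This settles the case $\tau\tau'=0$. For $b\ne0$,
$$\log g(b)\le-\log(1-W)-W\sum_i\varphi_i.\tag{14}$$
Averaging (14) under $\mu_v$ gives the bound on $\mathcal V$.

Now fix frozen $\tau,\tau'$ and drop the subscripts. Write $\alpha=E_\gamma\varphi$, $\beta=E_\gamma\varphi'$ and $\zeta=K/d$. By symmetry assume $\beta\le\alpha$, and put $t=-d\beta$. Under $P$ we have $b'\ne0$, so
$$D(P\|\gamma^{\otimes d})\ge\gamma^{\otimes d}(b'=0)=(1-p)^d(1+t/d)^d.$$
Here $(1-p)^d=W(1+Wp')^{-d}\ge0.97W$ and $(1+t/d)^d\ge1+t+0.49t_+^2+0.16t_+^3$. By (14), $E\log(gg')\le W(2.01-d\alpha-d\beta)$. Hence
$$\ell/W\le1.04+1.03t-0.475t_+^2-0.155t_+^3\le1.6.$$

It remains to treat the case $\ell>0$ and $|K|\le1$. The cubic is negative for $t\ge2$, and $\ell>0$ also forces $d\alpha+d\beta<2.01$. Thus $-2<d\beta\le d\alpha<4.01$. Put
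$$R(a,a')=E_\gamma(1-a\varphi)(1-a'\varphi')=1-a\alpha-a'\beta+aa'\zeta.$$
For $a\in[0,1]$ we have
$$0\le R(a,1)\le1+\tfrac5d,\qquad R(a,W)\ge1-\tfrac5d,\qquad R(a,1)-R(a,W)\le\tfrac3d.$$
So $X=R(a,W)^{d-2}$ and $Y=WR(a,1)^{d-2}$ satisfy $Y\le We^5<1$ and $Y/X\le We^{3.1}<\frac12$.

Let $F(a)=E_{\gamma^{\otimes d}}\big[g'\prod_i(1-a\varphi_i)\big]$. Using $(\alpha-\zeta)^2\le2(\alpha-W\zeta)^2+2(1-W)^2\zeta^2$, we get
$$F''(a)=\frac{d(d-1)}{1-W}\Big[(\alpha-W\zeta)^2X-(\alpha-\zeta)^2Y\Big]\ge-2K^2.$$
Since $F(0)\le1$, equations (11) and (13) give $E_{\gamma^{\otimes d}}[gg']\le1+WK^2$. By the Gibbs inequality, $\ell\le WK^2$. ∎

### 5.3 The clause term

Expand $\chi=1+\sum_{i,j\in\{1,2\}}\chi_{ij}\,\psi_i\otimes\psi_j$. The coefficients are given by
$$(1-\varepsilon)^2(\chi_{11},\chi_{12},\chi_{21},\chi_{22})=\big(E\tau\tau',\ -E[\tau;\tau'=0],\ -E[\tau';\tau=0],\ \nu_{00}-\varepsilon^2\big).$$
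Set
$$h=\tfrac74N(|\chi_{12}|+|\chi_{21}|)+\tfrac{49}{16}|\chi_{22}|,\qquad S=N^2|\chi_{11}|+h,\qquad z=(1-\eta)N^2r.$$

We have $|E[\tau;\tau'=0]|\le\varepsilon-\nu_{00}$. Pinsker's inequality, applied to the law of $\tau$ given $\tau'=0$, shows that $|E[\tau;\tau'=0]|$ and $2|\nu_{00}-\varepsilon^2|$ are both at most $\sqrt{2\varepsilon I}$. The same holds with the copies exchanged. Consequently
$$h\le3.55\varepsilon,\qquad h^2\le52\varepsilon I\le I/8.\tag{15}$$
By Lemma 2, we also have
$$S\le\min(r+8.6\eta,\ 1.012r+h),\qquad z\le r+3.01\eta,\qquad z\le1.0072r.\tag{16}$$

**Lemma 11.** *For every $L$,*
$$\frac dk\big(Q_L(1)-1\big)\le0.7042\cdot2^{1-k}\Big[E_k(z)+\binom k2h^2(1+S)^{k-2}\Big].$$

*Proof.* Expand $\prod_i\chi(\tau_i,\tau_i')$ and integrate. Each non-constant term is a product of coefficients $\chi_{ij}$ times $\pm m_{a,j}m_{a',j'}$. By Lemma 4, the terms with at least two coefficients other than $\chi_{11}$ total at most
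$$c^2\sum_{j\ge2}\binom kjh^j(1+N^2|\chi_{11}|)^{k-j}\le c^2\binom k2h^2(1+S)^{k-2}.$$

Any other nonzero term has an even number $a\ge2$ of factors $\chi_{11}$, possibly together with one factor $\chi_{22}$. We have $|\chi_{11}|\le r/(1-\eta)$ and $|\chi_{22}|\le\eta/(1-\eta)$. So these terms total at most
$$c^2\sum_{a\ge2\text{ even}}\binom ka\Big(\frac r{1-\eta}\Big)^a\big[N^{2a}+2(k-a)\eta\big]\le c^2(1-\eta)^{-2k}E_k(z),$$
where the bracket was bounded by $N^{2a}(1-\eta)^{-2(k-a)}$. Finally,
$$\frac dkc^2(1-\eta)^{-2k}\le\frac{2^{1-k}\log2}{Z_c^2}\le0.7042\cdot2^{1-k}.\qquad∎$$

### 5.4 Proof of Proposition 9

**Case $0.3\le r\le r_k$.** By (16), $S\le1$. So the second term in Lemma 11 is at most $0.3521\binom k2h^2<0.0008$. Use $D(P_L\|Q_L)\ge1-Q_L(1)$ in (12), together with (10) and Lemma 10:
$$\Delta\ge0.9976J(r)-0.7042\cdot2^{1-k}E_k(z)-0.0056.$$
For $r\le0.92$, Lemma 8 gives $\Delta\ge0.0004$. For $r>0.92$ we have $k\ge9$ and $z\le1-0.74/(k-1)$. The middle term is then at most $0.7042e^{-0.37}<0.49$, so again $\Delta\ge0.0004$. Since $I_v+I_c$ is bounded, this case is complete.

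**Case $r\le0.3$.** By (10), (15) and (16), we have $S\le0.32$ and $S^2\le3.2I$. Lemmas 8 and 11 give
$$\tfrac dk\big(Q_L(1)-1\big)\le0.194r^2+0.82h^2\le I/2.\tag{17}$$

We pay for the variable term by tilting the clause measure. Write $\ell^+=\max(\ell,0)$ and $\mathcal V^+=E_\nu\ell^+$. Let $t_{\tau\tau'}=4\ell_{\tau\tau'}/K_{\tau\tau'}$ when $\ell_{\tau\tau'}>0$, and $t_{\tau\tau'}=0$ otherwise. Lemma 10 gives
$$|t|\le6.4W,\qquad 2\ell^+\le tK-\frac{t^2}{12.8W}.\tag{18}$$
On pairs of clause words define $\Theta=\sum_it_{\tau_i\tau_i'}\varphi_i\varphi_i'$. The two sides of the coupling have the same edge law, so
$$\tfrac dk\sum_L\omega_n(L)E_{P_L}\Theta=E_\nu[tK].$$
A clause has at most one forcing slot, so $\sum_i\varphi_i^2\le1.001$ and $|\Theta|\le1$. The Gibbs inequality and $e^\Theta\le1+\Theta+\Theta^2$ yield
$$\tfrac dk\mathcal C\ge E_\nu[tK]-\tfrac dk\max_L\big[Q_L(1)-1+Q_L(\Theta)+Q_L(\Theta^2)\big].\tag{19}$$

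*The quadratic term.* On values, $Q_L=f(\tau)f(\tau')\,\nu^{\otimes k}$, where $f=\mu_L/\pi^{\otimes k}\le N\kappa^k/Z_c\le1.1$. Under the probability measure $f(\tau)\nu^{\otimes k}$, the first word has law $\mu_L$. Given that word, $\tau_i'$ has law $\nu(\cdot\mid\tau_i)$. Cauchy–Schwarz gives $\Theta^2\le1.001\sum_it_{\tau_i\tau'_i}^2\varphi_i^2$, and $E[\varphi_i^2\mid\tau_i=\pm1]=p'$. Hence
$$\tfrac dkQ_L(\Theta^2)\le1.1\cdot1.001\,dp'\,E_\nu t^2\le1.13\lambda\,E_\nu t^2\le\frac{E_\nu t^2}{25.6W}.\tag{20}$$

*The linear term.* Let $\psi$ be a monomial of type $(a,j)$ in the slots other than $i$. Under $\mu_L$, for $s=\pm1$,
$$E[\varphi_i\psi\mid\tau_i=s]=p'\big(E[\psi\mid\tau_i=s,b_i=1]-E[\psi\mid\tau_i=s]\big).$$
This vanishes when $\psi=1$. Otherwise, the first expectation on the right is $\pm1$. The second has absolute value at most $3cN^a(7/4)^j$, by Lemma 4 and the identity
$$\frac{\mathbf 1\{\tau=s\}}{\pi(s)}=1+\frac{s\psi_1+\varepsilon\psi_2}{1-\varepsilon}.$$
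Thus $|E[\varphi_i\psi\mid\tau_i=s]|\le1.03p'N^a(7/4)^j$. Expanding the factors $\chi$ at the other $k-1$ slots, and using $S\le0.32$, gives
$$\tfrac dk|Q_L(\Theta)|\le d(1.03p')^2\big((1+S)^{k-1}-1\big)E_\nu|t|\le S\,E_\nu|t|.\tag{21}$$

Combining (17)–(21),
$$I-2\mathcal V^++\tfrac dk\mathcal C\ge\frac I2+E_\nu\Big[\frac{t^2}{25.6W}-S|t|\Big]\ge\frac I2-6.4WS^2\ge0.4I.$$
By (12), $\Delta\ge0.4I+\mathcal V^+$. It follows that $\frac dk\mathcal C=\Delta-I+\mathcal V\le2\Delta$, and hence $I_c=kI+\mathcal C=O(\Delta)$. Data processing and convexity give $I_e\le I_c$. Finally $I_v\le\Delta+dI_e=O(\Delta)$. ∎

## 6. Proof of Theorem 1(2)

**Degrees $d_-\le d<d_\star$.** Section 4 verifies (H1)–(H4) for the cover model, and Proposition 9 gives (H5). By Proposition 3, whp there is a good cover, and hence a satisfying assignment.

**Degrees $d<d_-$.** The case $d=1$ is trivial. For $d\ge2$ we count assignments, as in [AM]. Take $\Sigma=\{\pm1\}$, with $\mu_v$ uniform on the constant words and $\mu_c$ uniform on the non-constant words. Declare every labelling good, and let $\mathcal U$ contain all laws.

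Conditions (H1), (H3) and (H4) are immediate. Condition (H2) holds because $\vartheta=1/(2^{k-1}-1)$ and $\log2+\frac dk\log(1-2^{1-k})>0$.

With $r=|E\tau\tau'|$, we have $I_v=I_e=I=J(r)$ and $\Delta=I+\frac dk\mathcal C$. Also $Q_L(1)=1+E_k(r)/(2^{k-1}-1)^2$. Therefore
$$\Delta\ge J(r)-2^{1-k}\log2\cdot E_k(r).\tag{22}$$
It suffices to show that the right side is at least a positive constant times $J(r)$. Then $I$ and $I_c=kI+\mathcal C$ are $O(\Delta)$, which gives (H5).

Lemma 8 gives this bound for $r\le0.92$. By compactness, it remains to prove positivity when $r=1-2\delta$ with $0\le\delta\le0.04$. If $\delta\ge0.37/(k-1)$, the subtracted term in (22) is at most $e^{-0.37}\log2<J(0.92)$.

Otherwise put $a=\lambda(1-(k-1)\delta/2)$, and write $H(\delta)$ for the binary entropy. The right side of (22) equals
$$\log2\,\big[1-(1-\delta)^k-\delta^k+2^{1-k}\big]-H(\delta)\ \ge\ 1.38\cdot2^{-k}-\big(H(\delta)-a\delta\big).$$
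If $\delta\le4\cdot2^{-k}$, then $H(\delta)-a\delta\le e^{-a}<1.36\cdot2^{-k}$. On the interval $[4\cdot2^{-k},\,0.37/(k-1)]$, the concave function $a-\log(e/\delta)$ is positive at both endpoints, so $H(\delta)\le\delta\log(e/\delta)\le a\delta$. In both cases the right side of (22) is positive.

Proposition 3 now gives satisfiability whp. This proves part 2. The last assertion of Theorem 1 follows from parts 1 and 2 and Theorem A. ∎
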